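\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\eps{\varepsilon}
\newcommand\rmi{\mathrm{i}}
\newcommand\ord{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Classification of the integrable planar Hamiltonian systems with rational homogeneous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all complex rational homogeneous potentials in the plane, of any degree $k\in\Z$, whose natural Hamiltonian system has an additional rational first integral. No genericity is assumed, and the degree of the integral is not bounded. Apart from $k=-2$, where every potential is integrable, there are four classical families and five isolated potentials, of degrees $3,3,4,7$ and $-3$. The last one, $x(16x^2+9y^2)/y^6$, appears to be new. For $k>0$ the same list holds for meromorphic integrals. The proof rests on two rigidity theorems, one at a pole of the potential and one at a Darboux point with a small eigenvalue.
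\end{abstract}

\section{Introduction}

\subsection{Known results}

Let $V\in\C(x,y)$ be non-constant and homogeneous of degree $k$, and let
\[
H=\tfrac12(p_x^2+p_y^2)+V(x,y).
\]
We call $V$ \emph{integrable} if there is a rational first integral independent of $H$. The potentials $V$ and $cV\circ A$, with $c\in\C^\star$ and $A\in\mathrm{O}(2,\C)$, are called \emph{equivalent}. We write
\[
z=x+\rmi y,\qquad w=x-\rmi y,\qquad r^2=zw,\qquad L=xp_y-yp_x,
\]
and $V=r^kU(\varphi)$ in polar coordinates. The lines $z=0$ and $w=0$ are \emph{isotropic}.

A \emph{Darboux point} is a vector $c\neq0$ with $V'(c)=c$. Proportional Darboux points are counted once. The Hessian $V''(c)$ has the eigenvalue $k-1$ and a second eigenvalue $\lambda$. For $k\ne0,2$, the non-isotropic Darboux points correspond to the critical points of $U$ with $U\neq0$, and there $\lambda=1+U''/(kU)$. Yoshida \cite{Yo} reduced the normal variational equation along the line $\C c$ to a hypergeometric equation with exponent differences
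\[
\frac1k,\qquad \frac12,\qquad \tau=\frac{\sqrt{(k-2)^2+8k\lambda}}{2k}.
\]
The next theorem is due to Morales and Ramis \cite{MR}. Duval and Maciejewski \cite{DM} removed the assumption that $V''(c)$ is diagonalizable.

\begin{theorem}[Morales--Ramis]\label{MR}
Let $V$ be integrable. If $k\geq3$, every Darboux point satisfies one of the following conditions, where the names refer to the projective monodromy group of the hypergeometric equation.
\begin{enumerate}
\item $\lambda=j+\frac k2j(j-1)$ with $j\in\Z$.
\item $\tau\in\frac12+\Z$ (dihedral).
\item $(k,\pm\tau \bmod\Z)$ is $(3,\frac13)$ (tetrahedral); $(3,\frac14)$ or $(4,\frac13)$ (octahedral); or $(3,\frac15)$, $(3,\frac25)$, $(5,\frac13)$ or $(5,\frac25)$ (icosahedral).
\end{enumerate}
If $k\leq-3$, the pair $(-k,1-\lambda)$ satisfies one of these conditions. If $k=-1$, then $\lambda=j-\frac12j(j-1)$ with $j\in\Z$.
\end{theorem}

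In all these cases $\lambda$ and $\tau$ are rational, and $\lambda\leq1$ when $k<0$.

These conditions were developed in order to list the integrable potentials. The classical examples are collected by Hietarinta \cite{H}. Polynomial potentials with an integral of degree at most four in the momenta are treated in \cite{NY,NMP}. Maciejewski and Przybylska found a relation between the eigenvalues at the different Darboux points. With it they settled the polynomial case for $k=3$, and for $k=4$ up to an exceptional family \cite{MP3,MP4}. The relation was extended to rational potentials in \cite{SP}. Bostan, Combot and Safey El Din \cite{BCS} turned it into an algorithm and obtained necessary conditions for polynomials up to degree nine, which leave undecided candidates already in degree five. Combot treated the eigenvalue $\lambda=1$ in \cite{C13}, and three eigenvalues in degree $-1$ in \cite{C16}. The monomials $z^aw^b$ were classified by Combot, Maciejewski and Przybylska \cite{CMP}.

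\subsection{The classification}

Put
\[
P_k=\frac{(x+r)^{k+1}-(x-r)^{k+1}}{r},\qquad V_*=\frac{x^3}{y^6}+\frac{9}{16}\,\frac{x}{y^4}.
\]
The function $P_k$ is even in $r$, so it is rational in $x,y$.

\begin{theorem}\label{main}
A non-constant homogeneous potential $V\in\C(x,y)$ of degree $k$ is integrable if and only if $k=-2$, or $V$ is equivalent to a potential of Table~\ref{tab}. For $k>0$, no other potential has an additional first integral meromorphic near the origin of $\C^4$.
\end{theorem}

\begin{table}[ht]
\caption{The integrable potentials of degree $k\neq-2$. Here $a,b,c\in\C$.}\label{tab}
\begin{center}
\renewcommand\arraystretch{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Row & $k$ & $V$ & First integral\\ \hline
1 & even, $\ne0$ & $r^k$ & $L$\\
2 & $\neq0$ & $x^k+cy^k$ & $p_x^2+2x^k$\\
3 & $\neq0,-1$ & $P_k$ & $Lp_y-y^2P_{k-1}$\\
4 & $\neq0$ & $z^{k-1}(az+bw)$ & $k(p_x+\rmi p_y)^2+4bz^k$\\ \hline
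5 & $3$ & $16x^3+3xy^2$ & quartic \cite{H,NY}\\
6 & $3$ & $x^3+\frac12xy^2+\frac{\rmi\sqrt3}{18}y^3$ & quartic \cite{H,NY}\\
7 & $4$ & $8x^4+6x^2y^2+y^4$ & quartic \cite{H,NY}\\
8 & $7$ & $z^2w^5$ & quartic \cite{NMP}\\
9 & $-3$ & $V_*$ & quartic, see \eqref{quartic}\\ \hline
\end{tabular}
\end{center}
\end{table}

\begin{remark}
Rows 1--8 are known. We have not found row 9 in the literature, although we have not excluded that it is a special case of a many-parameter family such as those of \cite{Ye}.

The earlier method enumerates the solutions of the eigenvalue relation, degree by degree. We use mainly the sign of that relation. It provides one Darboux point with $\lambda<1$, and we show that such a point determines a polynomial potential. This step is in the spirit of the higher variational equations of \cite{MRS} and of the uniqueness arguments of \cite{C16}.

For negative degree we work instead at a pole of $V$, where the system degenerates to an Emden--Fowler equation. The possible limits are among the classical solvable cases \cite{PZ}, and the problem is to decide which of their deformations keep a first integral.
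\end{remark}

\subsection{Generalities on first integrals}

A function of $q=(x,y)$ and $p=(p_x,p_y)$ is \emph{homogeneous} if it is an eigenfunction of the dilations $(q,p)\mapsto(\mu^2q,\mu^kp)$. The use of time reversal in the next proof comes from \cite{MPD}, where $V$ is a polynomial.

\begin{lemma}\label{poly}
An integrable $V$ has a first integral $F\in\C(q)[p]$, independent of $H$, which is homogeneous and is even or odd in $p$. If $V$ is a polynomial, so is $F$. If $k>0$ and there is an additional integral meromorphic near the origin, then $V$ is integrable.
\end{lemma}

\begin{proof}
Let $A\in\C(q)[p]$ be an irreducible factor of the numerator or denominator of an additional rational integral. Then $\dot A=(\Lambda_1+\Lambda_0)A$, with $\Lambda_i$ of degree $i$ in $p$. Normalize $A$ so that its part $A_{\rm top}$ of highest degree in $p$ is primitive over $\C[q]$. We have $p\cdot\partial_qA_{\rm top}=\Lambda_1A_{\rm top}$. By Gauss's lemma $\Lambda_1$ is a polynomial, and comparing degrees in $q$ gives $\Lambda_1=0$. Hence $A(q,p)A(q,-p)$ is a first integral.

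Every $H-c$ is irreducible. So if this product depends on $H$, it lies in $\C[H]$, and $A$ is a unit times some $H-c$. If that happened for all $A$, the original integral would be a function of $H$ times a first integral depending only on $q$, which is a constant. So there is an additional integral $F\in\C(q)[p]$.

Expand $F(\mu^2q,\mu^kp)$ in powers of $\mu$. The coefficients are homogeneous integrals, and so are their even and odd parts. At least one of these is independent of $H$. For $k>0$ the same expansion applies to a meromorphic germ at the origin and has rational coefficients. Finally, if $V$ is a polynomial, a pole of $F$ would be an invariant hypersurface with an equation in $q$ alone, and there is none.
\end{proof}

The integral $F$ is non-constant on a generic energy level, and on every non-zero level if $k\neq0$. We shall repeatedly fix the energy, use one coordinate as the time, and rescale the remaining variables by powers of $\eps$. After discarding constant terms and dividing by a power of $\eps$, the function $F$ becomes a \emph{formal integral}. By this we mean a conserved series $\Phi_0+\eps\Phi_1+\cdots$ with $\Phi_0$ non-constant.

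\begin{lemma}\label{beta}
If $u^{a-1}(1-u)^{b-1}du$ has a primitive in $u^a(1-u)^b\C(u)$, then one of $a$, $b$, $1-a-b$ is a positive integer.
\end{lemma}

\begin{proof}
Otherwise the primitive has the orders $a$, $b$, $1-a-b$ at $0,1,\infty$, and it has no poles elsewhere. This is impossible, because the sum of all its orders is zero.
\end{proof}

\subsection{The plan of the paper}

Section~2 describes $V$ near the isotropic lines and recalls the eigenvalue relation. Section~3 classifies the potentials with a non-isotropic pole. Section~4 classifies the polynomial potentials with a small eigenvalue. Theorem~\ref{main} is proved in Section~5, and Section~6 gives a consequence for more degrees of freedom.

\section{The isotropic lines and the eigenvalue relation}

Put $\zeta=z/w=e^{2\rmi\varphi}$. As $\zeta\to0$, and as $\zeta\to\infty$, the potential is asymptotic to a multiple of a monomial $z^aw^b$ with $a+b=k$. We call these two monomials the \emph{ends} of $V$. Let $\alpha$ and $\beta$ be the corresponding values of $(a-b)/2$. Thus $U$ behaves like $\zeta^\alpha$ at $0$ and like $\zeta^\beta$ at $\infty$.

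\begin{proposition}\label{ends}
Let $V$ be integrable with $k\neq-2$, and let $z^aw^b$ be an end of $V$. Then $(a,b)$ or $(b,a)$ is one of
\[
(0,k),\qquad (1,k-1)\ \text{with } k\neq0,\qquad (k/2,k/2),\qquad (2,5).
\]
\end{proposition}

\begin{proof}
Assume $a\neq b$. The substitution
\[
(z,w,p_z,p_w)\mapsto(\eps^2z,\ \eps^{-2}w,\ \eps^{a-b-2}p_z,\ \eps^{a-b+2}p_w)
\]
multiplies the symplectic form by a constant. Up to a rescaling, the lowest coefficient of $H$ in $\eps$ is $H_0=p_zp_w+z^aw^b$. The lowest coefficient of $F$ is an integral of $H_0$. If it depends on $H_0$, it equals $cH_0^j$ with $0\le 2j\leq\deg_pF$, and we replace $F$ by $F-cH^j$. Each $j$ occurs at most once, so $H_0$ is integrable.

By \cite{CMP}, if $H_0$ is rationally integrable, then $(a,b)$ or $(b,a)$ is $(0,j)$, $(1,j)$, $(j,j)$, $(j,-2-j)$ or $(2,5)$, with $j\in\Z$. It remains to exclude $(1,-1)$. Take $s=p_z$ as the time on the level $H_0=h\neq0$. Then
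\[
w=c_1e^{-s^2/2},\qquad p_w=e^{s^2/2}\Big(c_2-h\int e^{-s^2/2}ds\Big).
\]
The functions $s,w,p_w$ are algebraically independent, since the error function is not elementary. So the orbits are Zariski dense in the energy level, and there is no additional rational integral.
\end{proof}

For $|k|\geq3$ let $\Gamma$ be the curve
\[
\tfrac12p^2+\tfrac1kx^k=\tfrac1k,\qquad\text{with}\quad dt=dx/p.
\]

\begin{lemma}\label{two}
Let $(\omega_1,\omega_2)$ be $(x^{-2}dt,\,x^kdt)$, or $(dt,\,x^{k-d}dt)$ with $3\leq d<k$. Let $u(Y)$ be non-constant and $j\geq1$. Then a system
\[
dY=\eps^j\eta\,\omega_1+O(\eps^{j+1}),\qquad d\eta=-\eps^ju'(Y)\,\omega_2+O(\eps^{j+1})
\]
has no formal integral with coefficients rational on $\Gamma$.
\end{lemma}

\begin{proof}
Lemma~\ref{beta}, applied in the variable $x^k$, shows that neither form is exact. The $k$-th roots of unity, acting on $x$, multiply them by different characters. So the two forms are independent modulo exact forms. The term $\Phi_0$ is constant along $\Gamma$, and at order $j$ the form $\eta\,\partial_Y\Phi_0\,\omega_1-u'\,\partial_\eta\Phi_0\,\omega_2$ must be exact. Hence $\Phi_0$ is constant.
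\end{proof}

\begin{proposition}\label{rel}
Let $|k|\geq3$ or $k=-1$, and let $V$ be integrable and not a multiple of $r^k$. Then $\alpha\beta\neq0$, no non-isotropic Darboux point has $\lambda=1$, and
\begin{equation}\label{sum}
\sum\frac1{\lambda-1}=\frac k4\Big(\frac1\alpha-\frac1\beta\Big),
\end{equation}
where the sum is over the non-isotropic Darboux points. If $k<0$, the inequalities $\alpha<0<\beta$ cannot hold.
\end{proposition}

The statement about $\lambda=1$ is due to Combot \cite{C13,C16}, and \eqref{sum} is the relation of \cite{MP4,SP,BCS}.

\begin{proof}
Let $|k|\geq3$. We use $r$ as the time on the level $H=1/k$, and apply Lemma~\ref{two} with the first pair of forms.

If $\alpha=0$, we may write $U=1/k+a\zeta^j+\cdots$ with $a\neq0$. Put $\zeta=\eps^2e^{2\rmi Y}$ and $L=\eps^j\eta$. This gives the system of the lemma with $u=ae^{2\rmi jY}$, a contradiction. The case $\beta=0$ is symmetric.

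If $\lambda=1$ at $\varphi=0$, write $U=1/k+a\varphi^d+\cdots$ with $a\ne0$ and $d\geq3$. Put $\varphi=\eps^2Y$ and $L=\eps^d\eta$. Now the lemma applies with $u=aY^d$ and $j=d-2$.

For $k=-1$ the numbers $\alpha,\beta$ lie in $\frac12+\Z$. Moreover, by \cite{C16}, an integrable potential of degree $-1$ with a non-isotropic Darboux point at which $\lambda=1$ is a multiple of $1/r$.

The rational form $U\,d\zeta/(\zeta^2\,dU/d\zeta)$ has residue $1/\alpha$ at $0$, residue $-1/\beta$ at $\infty$, and residue $-4/(k(\lambda-1))$ at each Darboux point. It has no other poles. This proves \eqref{sum}. If $k<0$, all terms on the left are negative by Theorem~\ref{MR}, whereas $\alpha<0<\beta$ would make the right side positive.
\end{proof}

\section{Potentials with a non-isotropic pole}

This section proves the first rigidity theorem.

\begin{theorem}\label{poles}
Let $V$ be integrable with $k\neq-2$, and suppose that $V$ has a pole along a non-isotropic line. Then $k<0$ and $V$ is equivalent to $x^k+cy^k$, to $P_k$, or to $V_*$.
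\end{theorem}

\subsection{The limit equation}

We move the pole to $y=0$ and normalize
\begin{equation}\label{series}
V=\sum_{N\geq0}c_Nx^{\nu-N}y^{N-m},\qquad c_0=1,\quad m\geq1,\quad \nu=k+m.
\end{equation}
Replace $(x,y,p_y)$ by $(t,\eps y,\eps^{-m/2}p)$, fix $H=\frac12\eps^{-m-2}$, and use $t$ as the time. The motion of $(y,p)$ has the Hamiltonian
\begin{equation}\label{h}
h=\eps^{-2}\bigg(1-\sqrt{1-\eps^2\Big(p^2+2\sum\eps^Nc_Nt^{\nu-N}y^{N-m}\Big)}\,\bigg).
\end{equation}
It belongs to $R[[\eps]]$, where $R=\C[t^{\pm1},y^{\pm1},p]$. We call \eqref{series} \emph{admissible} if $h$ has a formal integral in $R[[\eps]]$. This holds whenever $V$ has an integral as in Lemma~\ref{poly}, even if $V$ and the coefficients of $F$ are only meromorphic along $y=0$.

At $\eps=0$ we have $h=e/2$, and the time derivative is $D=\partial_t+X$, where
\[
e=p^2+2t^\nu y^{-m},\qquad X=\{\,\cdot\,,e/2\}=p\,\partial_y+mt^\nu y^{-m-1}\partial_p.
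\]
Let $K=\C(t,e)$. The derivation $X$ acts $K$-linearly on $K[y^{\pm1}]\oplus pK[y^{\pm1}]$, which contains $R$. We write $u\equiv v$ if $u-v$ is in its image. The next two lemmas also hold when rational powers of $t$ are allowed.

\begin{lemma}\label{exact}
The kernel of $X$ is $K$. If $y^d\equiv0$, then
\[
d\in\{-1-m,\,-1-2m,\dots\}\quad\text{or}\quad d\in\{\tfrac m2-1,\,\tfrac{3m}2-1,\dots\}.
\]
In particular $1\not\equiv0$ if $m\neq2$. If $m\nmid d$ and $y^d$ is congruent to an element of $K$, then $y^d\equiv0$.
\end{lemma}

\begin{proof}
We have $Xu(y)=pu'(y)$ and
\begin{equation}\label{X}
X(y^{i+1}p)=(i+1)\,e\,y^i+(m-2-2i)\,t^\nu y^{i-m}.
\end{equation}
Let $i_-\leq i_+$ be the extreme indices in a non-zero sum $v=\sum a_iy^{i+1}p$. Then $Xv$ contains $y^{i_+}$ unless $i_+=-1$, and it contains $y^{i_--m}$ unless $i_-=m/2-1$. The two exceptions exclude each other. Since \eqref{X} respects the classes of $i$ modulo $m$, all the claims follow.
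\end{proof}

We grade $R$ by $\ord t=0$, $\ord y=-2$, $\ord p=m$. The component of order $\omega$ of $\phi$ is written $\phi_\omega$. The order of $\phi$ is that of its highest component, which we call its \emph{leading part}. The operator $X$ raises the order by $m+2$, and $\partial_t$ preserves it. For $m\neq2$ put
\[
\theta=\frac{\nu}{m-2},\qquad g=t^{2\theta}.
\]

\begin{lemma}\label{lead}
Suppose that $\phi$ and $D\phi$ have order at most $\omega$. Then $\phi_\omega=b(t)e^s$ with $s\geq0$, and $(D\phi)_\omega\equiv\partial_t\phi_\omega$. If $m\neq2$, then
\[
(D\phi)_\omega\equiv(b'-sbg'/g)\,e^s\in K.
\]
In particular, if $m\ne2$ and $\ord D\phi<\ord\phi$, the leading part of $\phi$ is a constant multiple of $(ge)^s$.
\end{lemma}

\begin{proof}
At order $\omega+m+2$ we get $X\phi_\omega=0$, and $R\cap K=\C[t^{\pm1},e]$. At order $\omega$ we get $(D\phi)_\omega=\partial_t\phi_\omega+X\phi_{\omega-m-2}$. Now use $\partial_te=2\nu t^{\nu-1}y^{-m}$ and $(m-2)t^\nu y^{-m}\equiv-e$.
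\end{proof}

\begin{proposition}\label{types}
An admissible series with $k\neq-2$ is of one of the following types, and the kernel of $D$ in $R$ is $\C[\Phi]$.
\begin{itemize}
\item[(C)] $m=-k$, and $\Phi=e$.
\item[(P)] $m=2\kappa-2$ with $\kappa=-k\geq3$, and $\Phi=te-yp$.
\item[(S)] $m=6$ and $k\in\{-3,-5\}$. With $f=t^\nu$,
\[
\Phi=fe^2-f'ype+\tfrac12f''y^2e-\tfrac12f'^2y^{-4}-\tfrac16f'''y^3p.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Psi\neq0$ satisfy $D\Psi=0$, and let $b(t)e^s$ be its leading part. We first show that $b$ is a polynomial of degree at most $2s$. The part of $\Psi$ of highest total degree $\delta$ in $(y,p)$ is killed by $\partial_t+p\partial_y$. It is therefore of the form $\sum_{j=0}^\delta a_jp^{\delta-j}(tp-y)^j$, and it contains the term $p^\delta\sum a_jt^j\neq0$. Comparing orders gives $\delta\leq2s$, and comparing degrees gives $2s\leq\delta$. Hence $b=\sum a_jt^j$.

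If $s=0$, then $b$ is constant and $\Psi-b$ is an integral of negative order, so $\Psi=b$. By admissibility there is thus an integral $\Psi$ with $s\geq1$. If $m=2$, then $\nu\ne0$, $1\equiv0$ and $y^{-2}\not\equiv0$. This contradicts $\partial_t(be^s)\equiv0$. So $m\neq2$, $b$ is proportional to $g^s$, and $0\leq\theta\leq1$.

The Ermakov--Lewis type expression $J=ge-g'yp+\frac12g''y^2$ satisfies $DJ=\frac12g'''y^2$. Suppose $g'''\neq0$. By Lemma~\ref{lead} we can subtract powers of $J$ from $\Psi$ until $\phi=\Psi-Q(J)$ satisfies $\ord\phi\leq\ord D\phi$. Here $Q$ is a polynomial of degree $s$, and $D\phi=-\frac12Q'(J)g'''y^2$. The same lemma shows that $y^2$ is congruent to an element of $K$. By Lemma~\ref{exact}, $m=1$ or $m=6$. But $m=1$ makes $\theta$ an integer, so that $g'''=0$.

Hence either $\theta\in\{0,\frac12,1\}$, or $m=6$ and $\nu\in\{1,3\}$. The value $\theta=1$ means $k=-2$. This leaves the three types.

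For (C) and (P) we have $\Phi=J$. For (S), the identity $D\Phi=0$ follows from
\[
De=2f'y^{-6},\qquad D(yp)=e+4fy^{-6},\qquad D(y^3p)=3y^2e,\qquad f''''=0.
\]
If $(ge)^s\in R$, then $s$ is even in type (S). In all three types $(ge)^s$ is therefore the leading part of a power of $\Phi$. Induction on $s$ gives $\ker D=\C[\Phi]$.
\end{proof}

\subsection{Comparison of two admissible potentials}

Let $R_*$ be obtained from $R$ by inverting all non-zero polynomials in $\Phi$. A formal integral has the form $Q(\Phi)+O(\eps)$. By the formal implicit function theorem it equals $Q(\mathcal F)$, where $\mathcal F=\Phi+O(\eps)$ is a formal integral in $R_*[[\eps]]$.

\begin{lemma}\label{compare}
\begin{enumerate}
\item If $\psi\in R\cap DR_*$ has order at most $\omega$, then $\psi_\omega$ is congruent to an element of $K$.
\item Let two admissible series with the same $k$ and $m$ first differ in the term $x^{k-d}y^d$. Put $M=t^{k-d}y^d$. Then $\{M,\Phi\}\in DR_*$.
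\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $Q(\Phi)\psi=D\phi$ with $\phi\in R$. Subtract powers of $\Phi$ from $\phi$ until $\ord\phi\leq\omega+\ord Q(\Phi)$. Then apply Lemma~\ref{lead}, noting that the leading part of $Q(\Phi)$ lies in $K$.

(2) Put $N=d+m\geq1$. The two Hamiltonians \eqref{h} differ by $c\eps^NM+O(\eps^{N+1})$ with $c\neq0$. Let $\mathcal F,\mathcal F'$ be their integrals, normalized as above, and write $\mathcal F-\mathcal F'=\eps^i\phi+\cdots$. If $i<N$, then $D\phi=0$, so $\phi=a(\Phi)$ for a rational function $a$. We replace $\mathcal F'$ by $\mathcal F'+\eps^ia(\mathcal F')$. In this way we reach $i=N$, where $D\phi=c\{M,\Phi\}$.
\end{proof}

In the next three lemmas $d$ is the exponent in Lemma~\ref{compare}(2), and $N=d+m$.

\begin{lemma}\label{typeC}
In type (C), $d=0$.
\end{lemma}

\begin{proof}
Here $D\phi=t^{-N}X(y^d)$ for some $\phi=\sum\phi_it^i$ with $\phi_i\in\C(e)[y^{\pm1},p]$. Comparing the coefficients of the negative powers of $t$, from the lowest up to $t^{-1}$, gives $X^N(y^d)=0$. If $d\neq0$, some $X^j(y^d)$ with $j\geq1$ is then a non-zero element of $K$. This contradicts $1\not\equiv0$.
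\end{proof}

\begin{lemma}\label{typeP}
In type (P), $d=0$.
\end{lemma}

\begin{proof}
\emph{First step: reduction to a recurrence.} Put $Y=t^{-1/2}y$, $\partial=2tD$ and $E=4\Phi$. Then
\[
(\partial Y)^2=Y^2+E-8Y^{2-2\kappa},\qquad
t\{M,\Phi\}=\partial\big(t^{-N/2}Y^d\big)+Nt^{-N/2}Y^d.
\]
Taking the coefficient of $t^{-N/2}$ in Lemma~\ref{compare}(2), we find that $(\partial-N)\chi=Y^d$ has a solution in $\C(E)[Y^{\pm1},\partial Y]$. Let $Nu$ be the part of $\chi$ which is even in $\partial Y$. Then $u\in\C(E)[Y^{\pm1}]$ and $Tu=Y^d$, where $T=\partial^2-N^2$. Rescaling $Y$ and $E$, we replace the constant $-8$ by $1$. Then
\[
TY^i=(i^2-N^2)Y^i+Ei(i-1)Y^{i-2}+i(i-\kappa)Y^{i-2\kappa},\qquad N=d+2\kappa-2.
\]
Assume $d\neq0$. The top exponent of $u$ is $d$ or $\pm N$, so it is at most $N$. Suppose that $u$ has an exponent $i<2\kappa$ other than $0$ and $\kappa$, and take the least one. Then $Tu$ contains $Y^{i-2\kappa}$, so $i=d+2\kappa>N$, which is impossible. Hence $u$ is a polynomial of degree at most $N$ whose only exponents below $2\kappa$ are $0$ and $\kappa$. It follows that $d>0$.

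\emph{Second step: signs.} Call a non-zero polynomial \emph{one-signed} if it is proportional to one with non-negative coefficients. Let $T_0=T|_{E=0}$. Let $v=\sum v_iY^i\in\C[Y]$ satisfy the same restrictions as $u$, with all exponents in one class $\rho$ modulo $2\kappa$. The coefficient of $Y^i$ in $T_0v$ is
\[
(i+2\kappa)(i+\kappa)\,v_{i+2\kappa}-(N^2-i^2)\,v_i.
\]
Solving this recurrence upwards in (a), and downwards in (b) and (c), we obtain the following.
\begin{itemize}
\item[(a)] If $T_0v$ is one-signed and $\kappa\nmid\rho$, then $v$ is one-signed of degree $N$. In particular $2\kappa\mid\rho-N$.
\item[(b)] If $T_0v$ is one-signed and $2\kappa\nmid\rho-N$, then $v$ is one-signed of the same degree as $T_0v$. By (a), $\kappa\mid\rho$.
\item[(c)] If $T_0v=0$ and $v\neq0$, then $v$ is one-signed of degree $N$, and $\kappa\mid N$.
\end{itemize}

\emph{Third step: expansion at $E=0$.} The operator $T$ commutes with $(Y,E)\mapsto(\mu Y,\mu^2E)$ when $\mu^{2\kappa}=1$. After averaging, $u=\sum_{l\geq l_0}E^lu_l$, where $u_{l_0}\neq0$ and $u_l$ has class $d-2l$. The equations are $T_0u_l=-u_{l-1}''$, with the extra term $Y^d$ on the right when $l=0$.

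Suppose $l_0<0$. By (c), $u_{l_0}$ is one-signed of degree $N$ and $\kappa\mid N$. Its class gives $\kappa\mid l_0-1$, so $l_0+1<0$. Now (b), applied to $u_{l_0+1}$, gives $\kappa\mid N-2$. This contradicts $\kappa\geq3$.

So $l_0=0$. By (b), $u_0$ is one-signed of degree $d$, and $\kappa\mid d$. By (a), $u_1$ is one-signed of degree $N\geq7$. By (b), $u_2$ is one-signed of degree $N-2$, and $\kappa\mid d-4$. Applying (b) to $u_3$ gives $\kappa\mid d-6$. Again this contradicts $\kappa\geq3$.
\end{proof}

\begin{lemma}\label{typeS}
In type (S), $d$ is even and $d\geq0$. Consequently every admissible series of this type is even in $y$.
\end{lemma}

\begin{proof}
The element $\psi=D(4feM)-\{M,\Phi\}$ has order at most $12-2d$. Its component of that order is
\[
4\partial_t(feM)+d\,f'M(e+2p^2)=t^{\nu-1}M\Big(\big(4(\nu+k-d)+3\nu d\big)e+2\nu(4-2d)fy^{-6}\Big).
\]
By \eqref{X}, $(4-2d)fy^{d-6}\equiv-(d+1)ey^d$. Since $k=\nu-6$, the component is congruent to $(\nu-4)(d+6)\,t^{\nu-1}eM$. The numerical factor is not zero. By Lemma~\ref{compare}(1), $y^d$ is congruent to an element of $K$. As $d>-6$, Lemma~\ref{exact} gives $d\in\{0,6,12,\dots\}\cup\{2,8,14,\dots\}$. For the last claim, compare $V(x,y)$ with $V(x,-y)$.
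\end{proof}

\subsection{Elimination of the exceptional poles}

\begin{lemma}\label{five}
There is no admissible series of type (S) with $k=-5$.
\end{lemma}

\begin{proof}
Here $\Phi=te^2-ype-\frac12y^{-4}$, and $c_1=0$ by Lemma~\ref{typeS}. At order $\eps^2$, conservation of $\mathcal F$ gives
\[
D\phi+\{\Phi,\ c_2t^{-1}y^{-4}+\tfrac18e^2\}=0,\qquad \phi\in R_*.
\]
A pole of $\phi$ at $t=0$ would give $D\phi$ a pole of order at least two. So $\phi$ is regular there, and $c_2\{\Phi|_{t=0},y^{-4}\}=0$. Thus $c_2=0$. Next, $\{\Phi,e^2\}=4eX\Phi=-4e\,\partial_t\Phi$, and
\[
e\,\partial_t\Phi=e^3+4te^2y^{-6}-2epy^{-5}=D\big(ype^2+\tfrac32ey^{-4}\big)-3y^{-10}.
\]
Hence $y^{-10}\in DR_*$, contrary to Lemmas~\ref{compare}(1) and~\ref{exact}.
\end{proof}

\begin{lemma}\label{Vstar}
The potential $V_*$ is integrable.
\end{lemma}

\begin{proof}
Put $u=x/y$, $W=u^2+\frac34$, and
\[
A=\tfrac32u^2W,\quad B=3uW^2,\quad C=-\tfrac12W^3,\quad G=4u^3W^3,\quad \Theta=\big(6u^2+\tfrac34\big)W.
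\]
The equations of motion give $\dot u=-Ly^{-2}$, $\dot y=p_y$, $\dot L=\Theta y^{-3}$ and $\dot p_y=A'y^{-4}$. The function
\begin{equation}\label{quartic}
F=L^3p_y+A\frac{L^2}{y^2}+B\frac{Lp_y}{y}+Cp_y^2+\frac{G}{y^3}
\end{equation}
is conserved, because
\[
2A+B'=3\Theta,\quad B+C'=0,\quad G'=2\Theta A+A'B,\quad 3G=\Theta B+2A'C.\qedhere
\]
\end{proof}

\begin{lemma}\label{three}
Let $V$ be rational and integrable with $k=-3$. Suppose that it has non-isotropic poles and that all of them are of type (S). Then $V$ is equivalent to $V_*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{typeS}, $V$ is invariant under the reflection in each non-isotropic polar line. These lines are finite in number, so after a rotation they are the lines $\varphi\in\frac\pi s\Z$ for some $s\geq1$. The function $U$ is even and has period $2\pi/s$. Since $U(\varphi+\pi)=-U(\varphi)$, the number $s$ is odd. Evenness gives $\beta=-\alpha$, so $\alpha\in\{\frac32,\frac52\}$ by Propositions~\ref{ends} and~\ref{rel}. Thus $U$ tends to zero at both ends, and up to a factor
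\[
U=\cos(s\varphi)\,\frac{1+b\sigma+c\sigma^2}{\sigma^3},\qquad \sigma=\sin^2(s\varphi).
\]
At $\varphi=0$ we have the expansions
\begin{align*}
U&=(s\varphi)^{-6}+\big(\tfrac12+b\big)(s\varphi)^{-4}+\big(\tfrac3{40}+\tfrac b6+c\big)(s\varphi)^{-2}+O(1),\\
r^3V_*&=\varphi^{-6}+\tfrac1{16}\varphi^{-4}+\tfrac1{480}\varphi^{-2}+O(1).
\end{align*}
By Lemmas~\ref{typeS} and~\ref{Vstar}, the two principal parts are proportional. Hence
\[
b=\frac1{16s^2}-\frac12,\qquad c=\frac{(s^2-1)(4s^2-1)}{480s^4}.
\]
For $s=1$ this is $V_*$. For $s>1$ we have $c\neq0$, so $\alpha=s/2$ and $s\in\{3,5\}$.

In these two cases the critical points of $U$ are given by $c\sigma^3+(3b-2c)\sigma^2+(5-4b)\sigma-6=0$, that is, by
\begin{align*}
28\sigma^3-5807\sigma^2+27108\sigma-23328&=0\qquad(s=3),\\
132\sigma^3-25139\sigma^2+116500\sigma-100000&=0\qquad(s=5).
\end{align*}
The first cubic has no root modulo $5$, and the second has none modulo $17$. So both are irreducible over $\Q$. In particular $U\neq0$ at their roots, and each root gives $2s$ Darboux points.

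The eigenvalue $\lambda$ is a rational function of $\sigma$ over $\Q$, and its values at the roots are rational by Theorem~\ref{MR}. So it is the same at all $6s$ points. Relation \eqref{sum} becomes $6s/(\lambda-1)=-3/s$, whence $\lambda=1-2s^2$. Then $36\tau^2=1+48s^2$ equals $433$ or $1201$. Neither is a square, which contradicts Theorem~\ref{MR}.
\end{proof}

\subsection{Proof of Theorem \ref{poles}}

Suppose that $V$ has a pole of type (C). Compare it with the admissible potential $y^k+cx^k$, choosing $c$ so that the coefficients of $x^k$ agree. A first difference would have $d\neq0$, so Lemma~\ref{typeC} gives $V=y^k+cx^k$.

Suppose that $V$ has a pole of type (P). The potentials $P_k+c(x+r)^{k+1}/r$, with $r=x+O(y^2)$, have a pole of this type. They are admissible, since they have the integral $Lp_y-y^2P_{k-1}-cy^2(x+r)^k/r$. Again $c$ adjusts the coefficient of $x^k$. By Lemma~\ref{typeP}, $V$ is proportional to one of them, and rationality forces $c=0$.

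Otherwise all non-isotropic poles are of type (S), and Lemmas~\ref{five} and~\ref{three} apply.\qed

\section{Polynomial potentials with a small eigenvalue}

This section proves the second rigidity theorem.

\begin{theorem}\label{small}
Let $V$ be an integrable polynomial of degree $k\geq3$ which has a non-isotropic Darboux point with $\lambda<1$. Then $V$ is equivalent to a potential in row 2, 3, 5, 6 or 7 of Table~\ref{tab}.
\end{theorem}

We normalize
\[
V=\frac{x^k}k+\frac\lambda2x^{k-2}y^2+\sum_{d=3}^ka_dx^{k-d}y^d,
\]
and use $x$ as the time on the level $H=1/k$, near the orbit $\Gamma$ in $y=p_y=0$. By Theorem~\ref{MR}, either $\lambda=0$, or $\lambda>0$ and the monodromy is finite.

\subsection{The case $\lambda=0$}

Suppose that the least $d$ with $a_d\neq0$ is smaller than $k$. Put $y=\eps^2Y$ and $p_y=\eps^d\eta$. We obtain the system of Lemma~\ref{two} with the second pair of forms, $u=a_dY^d$ and $j=d-2$. This is a contradiction, so $V=x^k/k+a_ky^k$.

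\subsection{Theory for finite monodromy}

Put $h_2=\frac12(p_y^2+\lambda x^{k-2}y^2)$. On the energy level, the expansion in $(y,p_y)$ of the reduced Hamiltonian form is $-p_xdx=-p\,dx+h_2\,dt+\Omega_3+\Omega_4+\cdots$, where
\[
\Omega_3=a_3x^{k-3}y^3dt,\qquad \Omega_4=\Big(a_4x^{k-4}y^4+\frac{h_2^2}{2p^2}\Big)dt.
\]
Here $a_4=0$ if $k=3$. The equation $\ddot y=-\lambda x^{k-2}y$ has a basis $y_+,y_-$ of rational solutions on a finite Galois cover $\widetilde\Gamma$ of $\Gamma$. Put
\[
y=\eps(\xi y_++\eta y_-),\qquad p_y=\eps(\xi\dot y_++\eta\dot y_-).
\]
Then $(\xi,\eta)$ moves with the Hamiltonian $\eps\Omega_3+\eps^2\Omega_4+\cdots$. Each $\Omega_d$ is now a binary form of degree $d$ in $\xi,\eta$, whose coefficients are rational $1$-forms on $\widetilde\Gamma$. Square brackets denote classes modulo exact forms.

The polynomial integral $F$ gives a formal integral $\sum\eps^i\Phi_i$, where $\Phi_0$ is a binary form with constant coefficients. The equations of orders one and two give
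\[
\{\Phi_0,[\Omega_d]\}=0\qquad\text{for $d=3$, and also for $d=4$ if $a_3=0$.}
\]
Two commuting binary forms have proportional powers. So if $[\Omega_d]\neq0$ for such a $d$, then:
\begin{itemize}
\item[(I)] the coefficients of $[\Omega_d]$ span a one-dimensional space;
\item[(II)] the projective monodromy group of the hypergeometric equation has an orbit of at most $d$ points.
\end{itemize}
To see (II), note that $\Phi_0$ has at most $d$ distinct linear factors. Since $F$ is homogeneous and has a parity, $\Phi_0$ is an eigenfunction of the symmetries
\begin{equation}\label{sym}
(x,y)\mapsto(\mu x,\mu y)\ \text{ with }\mu^k=1,\qquad (p,p_y)\mapsto(-p,-p_y).
\end{equation}
Thus $\Phi_0=0$ is an algebraic equation over $\C(x^k)$ for the logarithmic derivative $xp_y/(py)$. As $x^k$ is the hypergeometric variable, the monodromy permutes its roots.

\begin{lemma}\label{nonzero}
Let $\lambda>0$. Let $d=3$ and $a_3\neq0$, or let $d=4$. Suppose that
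\begin{equation}\label{nonres}
(i-j)\tau+\frac{(d-2)(k+2)}{2k}\notin2\Z\qquad\text{for all } i,j\geq0 \text{ with } i+j=d.
\end{equation}
Then $[\Omega_d]\neq0$.
\end{lemma}

\begin{proof}
Give $x,y$ the weight $1$ and $p,p_y$ the weight $k/2$. Put $E=\frac k2p^2+x^k$, which equals $1$ on $\Gamma$. There we have $p^{-2}=\frac{d}{dt}(x/p)+\frac k2-1$. Integration by parts shows that $[\Omega_d]=[W_d\,dt]$, where $W_3=a_3x^{k-3}y^3$ and
\[
W_4=a_4Ex^{k-4}y^4+\gamma\,(p_y^2+\lambda x^{k-2}y^2)(p_y^2-3\lambda x^{k-2}y^2),\qquad \gamma=\frac{k-2}{16}.
\]
Suppose that $W_d=\dot G$ along the linear flow, where $G$ is a form of degree $d$ in $(y,p_y)$. By averaging over the Galois group we make its coefficients rational on $\Gamma$. They are then polynomials in $x,p$, because the linear system is regular on the affine curve.

Next we average over \eqref{sym} and homogenize by means of $E$. We obtain a weighted homogeneous polynomial $G$, odd in the momenta, with $\dot G=E^lW_d$ for some $l\geq0$. Its weight is $k/2+1+(l+d-3)k$. Take $l$ minimal.

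If $l>0$, then $G$ is a non-zero first integral of the linear flow over a component of $E=0$. There the solutions are $x^{\rho_\pm}$, with $\rho_\pm=(2-k)/4\pm k\tau/2$. The corresponding linear integrals have the weights $(k+2)/4\pm k\tau/2$. The weight of $G$ is a sum of $d$ of these, contrary to \eqref{nonres}. So $l=0$.

For $d=3$ there is no monomial of the required degree, weight and parity. For $d=4$ we must have
\[
G=g_1yp_y^3+g_2x^{k-2}y^3p_y+g_3x^{k-3}py^4.
\]
The equation $\dot G=W_4$ then reads
\[
g_1=\gamma,\quad g_2=\frac{\gamma\lambda}3,\quad g_3=-\frac{k-2}4g_2,\quad
\frac k2a_4=(k-3)g_3,\quad 3\gamma\lambda^2=\lambda g_2+g_3+a_4.
\]
These relations give $\lambda=-3(k-2)^2/(32k)$, contrary to $\lambda>0$.
\end{proof}

\subsection{Elimination of the octahedral and icosahedral cases}

For $d=3$, the second term of \eqref{nonres} is $\frac56,\frac34,\frac7{10}$ when $k=3,4,5$. Comparing denominators shows that \eqref{nonres} holds throughout item 3 of Theorem~\ref{MR}. The smallest orbits of the tetrahedral, octahedral and icosahedral groups have $4$, $6$ and $12$ points. By (II), $a_3=0$ in all these cases.

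For $d=4$, the second term is $\frac53,\frac32,\frac75$. Condition \eqref{nonres} holds in the octahedral and icosahedral cases. For $k=3,4$ this follows from the denominators. For $k=5$, fifteen times the left side is an odd integer. So (II) excludes these cases. There remain the dihedral case, and the tetrahedral case with $k=3$ and $a_3=0$.

\subsection{The dihedral case with $k\geq4$}

Here $\lambda=(k-1)/(2k)$. With $s=p\sqrt{k/2}$, we can take
\[
y_\pm=(1\pm s)^{1/k},\qquad x=y_+y_-,\qquad \widetilde\Gamma:\ y_+^k+y_-^k=2.
\]
Multiply $y_+$ and $y_-$ by $k$-th roots of unity $\mu_1$ and $\mu_2$. The coefficient of $\xi^i\eta^j$ in $\Omega_d$, and in $M_d=x^{k-d}y^ddt$, is then multiplied by $\mu_1^{1-j}\mu_2^{1-i}$. Non-zero classes with different characters are linearly independent.

The coefficient of $\xi^d$ in $M_d$ is proportional to $(1+s)^{1/k}(1-s)^{(1-d)/k}ds$. By Lemma~\ref{beta} it is not exact for $3\leq d\leq k$. The same holds for $\eta^d$. The two characters differ when $d<k$, so (I) gives $a_3=0$.

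Let $P$ be the multiple of $P_k$ with first term $x^k/k$. It has the same $\lambda$, and it is even in $y$. Its quadratic integral gives a formal integral $\mathcal G$ whose first term is a quadratic form in $\xi,\eta$. This form is invariant under the Galois group $\mu_1\mu_2=1$ of $\widetilde\Gamma/\Gamma$, so we may take $\mathcal G=\xi\eta+O(\eps)$. Therefore
\[
[\Omega_4^P]=[\omega]\,(\xi\eta)^2.
\]
Here $[\omega]\neq0$ by Lemma~\ref{nonzero}, and its character $(\mu_1\mu_2)^{-1}$ differs from that of the coefficient of $\xi^d$ in $M_d$. Suppose now that
\[
V-P=\delta\, x^{k-d}y^d+O(y^{d+1}),\qquad \delta\neq0,\quad 4\leq d\leq k.
\]

\paragraph{The case $d=4$.} We have $[\Omega_4]=[\omega](\xi\eta)^2+\delta[M_4]$. For $k\geq5$, the coefficients of $\xi^4$ and $\eta^4$ contradict (I). For $k=4$, condition (I) forces the coefficient of $\xi^2\eta^2$ to vanish. Since $[\omega]\neq0$, at most one value of $\delta$ is possible. The potential in row 7 is integrable, has $\lambda=3/8$ on $y=0$, and is not proportional to $P_4$. So $V$ is a multiple of it.

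\paragraph{The case $d\geq5$.} Now $\Omega_4=\Omega_4^P$, so the formal integral $\mathcal F$ of $V$ can be taken to begin with $(\xi\eta)^n$, $n\geq1$. Let $a(u)=u^n+O(\eps)$ be a polynomial in $u$ and $\eps$, and put
\[
\Delta=\mathcal F-a(\mathcal G)=\eps^j(\Psi_0+\eps\Psi_1+\cdots).
\]
Along the flow of $V$, the differential of $\Delta$ is $-\eps^{d-2}\delta\{(\xi\eta)^n,M_d\}+O(\eps^{d-1})$.

If $j<d-4$, the equations of orders $j$ and $j+2$ show that $\Psi_0$ has constant coefficients and commutes with $[\Omega_4]$. It is then a polynomial in $\xi\eta$, and we absorb it into $a$. So we may take $j=d-4$, allowing $\Psi_0=0$. The equation of order $d-2$ gives
\[
\{\Psi_0,(\xi\eta)^2\}\,[\omega]=-\delta\,\{(\xi\eta)^n,[M_d]\}.
\]
Comparing the coefficients of $\xi^d(\xi\eta)^{n-1}$, we see that the coefficient of $\xi^d$ in $[M_d]$ is a multiple of $[\omega]$. This is impossible, since it is non-zero and has another character.

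Hence $V$ belongs to row 3 or row 7.

\subsection{The case $k=3$}

The result is that of \cite{MP3}. We include the short argument that remains.

Suppose $a_3=0$. The dihedral and tetrahedral values below $1$ are $\frac13,\frac18,\frac58$. The first two give rows 3 and 5. The other Darboux points of $x^3/3+\lambda xy^2/2$ have the eigenvalue $2/\lambda-1$. For $\lambda=\frac58$ this is $\frac{11}5$, which Theorem~\ref{MR} does not allow.

Suppose $a_3\neq0$. Then $\lambda=\frac13$, and we may take $V=x^3+\frac12xy^2+cy^3$ with $c\neq0$. The other slopes $u=y/x$ with $xV_y=yV_x$ are the two roots of $u^2-6cu+4=0$. Unless $u^2=-6$, such a root gives a Darboux point with eigenvalue $10/(6+u^2)$. If one root has $u^2=-6$, the other gives the eigenvalue $3$, which is not allowed. So we have two eigenvalues $\lambda_1\leq\lambda_2$, and they satisfy
\[
(\lambda_1-3)(\lambda_2-3)=4.
\]
Thus $\lambda_1\leq1$ or $3<\lambda_1\leq5$.

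In the first case the point is non-isotropic, and $\lambda_1\neq1$ by Proposition~\ref{rel}. The value $\lambda_1=\frac13$ gives $\lambda_2=\frac32$, which is not allowed. Any other value leads to a case already treated.

In the second case the allowed values of $\lambda_1$ are
\[
5,\qquad \tfrac{10}3,\qquad \tfrac{33}8,\qquad \tfrac{437}{96},\qquad \tfrac{2279}{600},\qquad \tfrac{2891}{600}.
\]
For the last four, $\lambda_2$ has denominator $9$, $149$, $479$ or $1091$, whereas every allowed denominator divides $2400$. The value $5$ gives $c=0$. The value $\frac{10}3$ gives $c^2=-1/108$, which is row 6. This completes the proof of Theorem~\ref{small}.\qed

\section{Proof of Theorem \ref{main}}

For $k=-2$ the function $L^2+2r^2V$ is a first integral. The potentials of Table~\ref{tab} have the integrals indicated there. The statement about meromorphic integrals follows from the first statement and Lemma~\ref{poly}.

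Conversely, let $V$ be integrable with $k\neq-2$. If $V$ has a non-isotropic pole, Theorem~\ref{poles} applies. Otherwise $V$ is a Laurent polynomial in $z,w$. Its ends are its extreme monomials, and $\alpha\leq\beta$. If $\alpha=\beta$, Proposition~\ref{ends} puts $V$ in row 1, 4 or 8. So assume $\alpha<\beta$.

Proposition~\ref{ends} now excludes $k=0$, and it shows that $V$ is a polynomial when $k>0$. Every linear or quadratic form is equivalent to one in row 2 or row 4. We may therefore assume $|k|\geq3$ or $k=-1$, so that Proposition~\ref{rel} applies and $\alpha\beta\neq0$.

Suppose $\alpha<0<\beta$. Then $k\geq3$ and the right side of \eqref{sum} is negative. Some non-isotropic Darboux point has $\lambda<1$, and Theorem~\ref{small} applies.

In the remaining case we may assume $0<\alpha<\beta$, after exchanging $z$ and $w$ if necessary. Proposition~\ref{ends} leaves three possibilities.
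\begin{itemize}
\item $k<0$, and the ends are $w^k$ and $zw^{k-1}$. This is row 4.
\item $k\geq3$, and the ends are $z^{k-1}w$ and $z^k$. This is also row 4.
\item $k=7$, $\alpha=\frac32$ and $\beta\in\{\frac52,\frac72\}$.
\end{itemize}
In the last case the right side of \eqref{sum} is $\frac7{15}$ or $\frac23$. There are at most $\beta-\alpha\leq2$ non-isotropic Darboux points. By Theorem~\ref{MR} each has $\lambda<1$ or $\lambda\geq6$. So the left side is at most $\frac25$, and this case does not occur.\qed

\section{About the applications of Theorem \ref{main}}

By Theorem~\ref{main}, a meromorphically integrable homogeneous polynomial potential of degree $k\geq5$ has an additional integral of degree at most two in the momenta, unless it is equivalent to $z^2w^5$. So the bound on the degree of the integral in \cite{NY,NMP} can be removed, and the candidates left open in \cite{BCS} are decided by comparison with Table~\ref{tab}.

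The theorem also gives an obstruction in any number of degrees of freedom. It constrains the whole restriction of the potential to an invariant plane.

\begin{corollary}
Let $W$ be a rational homogeneous potential on $\C^n$, of degree $k\neq-2$, which is Liouville integrable with rational first integrals. Let $\Pi$ be a plane through the origin on which $\sum q_i^2$ is non-degenerate. Suppose that $\Pi$ is not contained in the polar set of $W$, and that $\operatorname{grad}W$ is tangent to $\Pi$ along $\Pi$. Then $W|_\Pi$ is constant or is equivalent to a potential of Table~\ref{tab}.
\end{corollary}

\begin{proof}
Expand the $n$ commuting integrals in the $2n-4$ canonical variables normal to $T^*\Pi$. By Ziglin's lemma \cite{Z}, after replacing the integrals by polynomials in them, we may assume that their lowest homogeneous parts $G_1,\dots,G_n$ are algebraically independent. The $G_i$ are conserved by the flow on $T^*\Pi$ together with its normal variational equation.

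The lowest order part of the Poisson bracket is the bracket in the normal variables, so the $G_i$ commute for that bracket. Hence their transcendence degree over $\C(T^*\Pi)$ is at most $n-2$. The ideal of their relations over this field is stable under time differentiation of the coefficients. It is therefore defined over the subfield $I$ of rational first integrals of $W|_\Pi$. Since the $G_i$ are independent over $\C$, the field $I$ has transcendence degree at least two. Thus $W|_\Pi$ is constant or integrable, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
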